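\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Mass}{Mass}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Seshadri constants of superspecial abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost all superspecial principally polarized abelian varieties of dimension $g$ in characteristic $p$ have Seshadri constant at least $10^{-6}g/p$. Hence the Seshadri constant of the generic principally polarized abelian variety grows linearly with the dimension in every fixed characteristic.
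\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Let $k$ be an algebraically closed field. Let $(A,\lambda)$ be a principally polarized abelian variety of dimension $g$ over $k$, and let $\Theta$ be a theta divisor. The \emph{Seshadri constant} of $(A,\lambda)$ is
\begin{equation}\label{eq:11}
 \eps(A,\lambda):=\inf_{C}\frac{\Theta\cdot C}{\mult_0C},
\end{equation}
where $C$ runs through the integral curves in $A$ that contain the origin. One always has $1\le \eps(A,\lambda)\le (g!)^{1/g}$. The lower bound is attained by products of elliptic curves, and the upper bound is asymptotic to $g/e$. Over the complex numbers the upper bound gives the true order of magnitude.

\begin{thm}[Lazarsfeld \cite{lazarsfeld}, using Buser--Sarnak \cite{buser-sarnak}]\label{11}
A very general complex principally polarized abelian variety of dimension $g$ satisfies
\[ \eps(A,\lambda)\ge \tfrac14\,(2\cdot g!)^{1/g}. \]
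\end{thm}

Bauer \cite{bauer} extended this to other polarizations. The proof is transcendental. It bounds $\eps(A,\lambda)$ from below by the length of the shortest period, and then averages over all period lattices. By spreading out, one gets a similar bound in characteristic $p$ when $p$ is large in terms of $g$. This says nothing for fixed $p$ and growing $g$, because Seshadri constants can drop under reduction. Seshadri constants in positive characteristic are studied by Musta\c{t}\u{a}--Schwede \cite{mustata-schwede} and Murayama \cite{murayama}, but as far as we know the linear growth has not been established in any positive characteristic.

From now on $k$ has characteristic $p>0$. We replace the space of period lattices by a finite set, namely the set $\Lambda_g$ of isomorphism classes of pairs $(A,\lambda)$ of dimension $g$ in which $A$ is \emph{superspecial}, that is, a product of supersingular elliptic curves. For $\Lambda\subset\Lambda_g$ put
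\[ \Mass(\Lambda):=\sum_{(A,\lambda)\in\Lambda}|\Aut(A,\lambda)|^{-1}. \]
By Ekedahl \cite{ekedahl} and Hashimoto--Ibukiyama \cite{hashimoto-ibukiyama}, the total mass is
\[ \Mass(\Lambda_g)=2^{-g}\prod_{i=1}^g|\zeta(1-2i)|\,\bigl(p^i+(-1)^i\bigr). \]
Our main result is the following.

\begin{thm}\label{12}
For every prime $p$ and every $g\ge1$,
\begin{equation}\label{eq:12}
 \Mass\Bigl\{(A,\lambda)\in\Lambda_g\ \Big|\ \eps(A,\lambda)<\frac{g}{10^6\,p}\Bigr\}
 \le e^{-g/100}\,\Mass(\Lambda_g).
\end{equation}
\end{thm}

In particular, if $E$ is a supersingular elliptic curve and $g\ge 2$, then $E^g$ carries a principal polarization with Seshadri constant at least $10^{-6}g/p$. Passing to the generic point of the moduli space, we obtain the analogue of Theorem~\ref{11}.

\begin{thm}\label{13}
The geometric generic principally polarized abelian variety of dimension $g$ in characteristic $p$ satisfies
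\[ \frac{g}{10^6\,p}\le\eps(A,\lambda)\le (g!)^{1/g}. \]
For each $s<10^{-6}g/p$, the inequality $\eps(A,\lambda)\ge s$ holds on a dense open subset of the moduli space over $k$.
\end{thm}

The same argument, applied with $p=2$, gives a purely algebraic proof of linear growth in characteristic zero, with a much smaller constant than that of Theorem~\ref{11}. We have not tried to optimize the number $10^6$. The factor $p$ comes from the method, and we do not obtain a constant independent of $p$.

The proof has four steps. In Section~\ref{sec:2} we show that the tangent lines of all curves for which the quotient in (\ref{eq:11}) is small lie on a cycle of small dimension and small degree. In Section~\ref{sec:3} we deduce that the orthogonal complement of a random isotropic subspace of a Hermitian space over $\F_{p^2}$ contains none of these lines. In Section~\ref{sec:4} we use Dieudonn\'e modules to attach to a superspecial point its neighbours, in the manner of Kneser \cite{kneser}. Passing to a typical neighbour multiplies every small quotient by $p$. In Section~\ref{sec:5} we observe that this passage preserves the mass, so that small quotients must be rare.

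\medskip
\noindent{\bf Notation.} We put $q:=p^2$. We write $W$ for the ring of Witt vectors of $k$, $\sigma$ for its Frobenius, and $\Z_q\subset W$ for the Witt vectors of $\F_q$. Dieudonn\'e modules are covariant. For a vector space $T$, the space of lines in $T$ is $\PP(T)$. The order of vanishing of a section or a form $G$ at a point $z$ is $\mult_zG$. Degrees and multiplicities of subvarieties are extended linearly to $\Q$-cycles, which may have components of different dimensions. Finally,
\begin{equation}\label{eq:13}
 t:=10^{-6}g,\qquad j:=\lfloor g/3\rfloor .
\end{equation}

\section{Tangent lines of curves of small degree}\label{sec:2}

In this section $(A,\lambda)$ is any principally polarized abelian variety of dimension $g$ over $k$, and $T:=\Lie A$.

By a \emph{curve} in an abelian variety we mean a non-constant morphism $f$ from a smooth connected projective curve $C$ whose image contains $0$. Write the scheme $f^{-1}(0)$ as a divisor $\sum_P m_P(f)\,P$. For a curve in $A$ put
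\[ m(f):=\sum_Pm_P(f),\qquad d(f):=\deg f^*\mathcal O_A(\Theta). \]
The numbers $m(f)$ and $d(f)$ are the multiplicity at $0$ and the degree of $f(C)$, both multiplied by the degree of $C\to f(C)$. Hence $\eps(A,\lambda)=\inf_f d(f)/m(f)$.

Let $P\in f^{-1}(0)$, and let $u$ be a local parameter at $P$. In local coordinates on $A$ one has $f=v\,u^{m_P(f)}+\cdots$ with $0\ne v\in T$. We call $[v]\in\PP(T)$ the \emph{tangent} of $f$ at $P$. It is the image of $P$ under the lift of $f$ to the blow-up of $A$ at $0$. Define the set
\[ Z(A,\lambda):=\{\text{tangents of curves $f$ with } d(f)<t\,m(f)\}\subset\PP(T). \]

The first lemma is well known (see \cite{nakamaye}), and its proof does not depend on the characteristic.

\begin{lemma}\label{21}
One has $\eps(A,\lambda)\ge1$.
\end{lemma}

\begin{proof}
Let $C\subset A$ be an integral curve through $0$. If $C\subset\Theta-x$ for all $x\in\Theta$, then translation by the points of $C$ preserves each component of $\Theta$, which contradicts ampleness. So some translate of $\Theta$ contains $0$ but not $C$, and $\Theta\cdot C\ge\mult_0C$.
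\end{proof}

By this lemma the set in (\ref{eq:12}) is empty for $g\le10^6$. {\it We assume $g>10^6$ until the end of Section~\ref{sec:4}.}

\begin{thm}[Hacon \cite{hacon}]\label{22}
For $n\ge1$, every non-zero $\xi\in H^0(A,\mathcal O_A(n\Theta))$ satisfies $\mult_0\xi\le ng$.
\end{thm}

If $\mult_0\xi=s$, we write $\xi_s\in\Sym^sT^*$ for the initial form of $\xi$, taken with respect to a fixed trivialization of $\mathcal O_A(\Theta)$ at $0$. The next lemma is the differentiation argument of Ein--K\"uchle--Lazarsfeld \cite{ekl} and Nakamaye \cite{nakamaye}. Because of the group law, it remains valid in characteristic $p$.

\begin{lemma}\label{23}
Let $0\ne\xi\in H^0(A,\mathcal O_A(n\Theta))$ and $s=\mult_0\xi$. Then $\mult_z\xi_s\ge s-nt$ for all $z\in Z(A,\lambda)$.
\end{lemma}

\begin{proof}
Let $z$ be a tangent of a curve $f:C\to A$ with $d(f)<t\,m(f)$. Let $\mu\le s$ be the minimum of $\mult_{f(c)}\xi$ over $c\in C(k)$. Consider
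\[ \Phi:C\times A\to A,\qquad (c,x)\mapsto f(c)+x, \]
and let $x_1,\dots,x_g$ be local coordinates on $A$ at $0$. Locally along $C\times\{0\}$ we can expand $\Phi^*\xi=\sum_\beta a_\beta(c)x^\beta$. For each $c$, the least $|\beta|$ with $a_\beta(c)\neq0$ is $\mult_{f(c)}\xi$. Hence $a_\beta=0$ for $|\beta|<\mu$, and the $a_\beta$ with $|\beta|=\mu$ are global sections of $f^*\mathcal O_A(n\Theta)$, not all zero.

At a point $(P,0)$ with $f(P)=0$, the section $\Phi^*\xi$ lies in $(u^{m_P(f)},x_1,\dots,x_g)^s$. So each $a_\beta$ with $|\beta|=\mu$ vanishes at $P$ to order at least $(s-\mu)m_P(f)$. This gives $(s-\mu)\,m(f)\le n\,d(f)$, and therefore $\mu\ge s-nt$.

The strict transform of the divisor of $\xi$ on the blow-up of $A$ at $0$ has multiplicity at least $\mu$ at the general point of the lift of $f$. By semicontinuity the same holds at $z$. Its restriction to the exceptional divisor is the divisor of $\xi_s$, so $\mult_z\xi_s\ge\mu$.
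\end{proof}

We next count initial monomials. Counts of this kind are standard in the theory of infinitesimal Okounkov bodies and successive minima \cite{lazarsfeld-mustata,ambro-ito}. On complex abelian varieties they have been combined with differentiation by Lozovanu \cite{lozovanu}.

\begin{lemma}\label{24}
Let $Y\subset\PP(T)$ be an irreducible closed subvariety with $\dim Y\ge g/7$. There is a form $G$ of positive degree, not identically zero on $Y$, such that
\[ \mult_zG\ge 0.979\,\deg G\qquad\text{for all } z\in Z(A,\lambda). \]
\end{lemma}

\begin{proof}
Put $t_1:=g/21000$ and $\rho:=\dim Y+1$. Write $\mult_Y$ for the multiplicity at a general point of $Y$. We claim that there are an integer $n$ and a non-zero section $\xi$ of $\mathcal O_A(n\Theta)$, of some order $s$ at $0$, such that
\begin{equation}\label{eq:21}
 s-\mult_Y\xi_s>nt_1.
\end{equation}

Suppose not. Let $R_{n,s}\subset\Sym^sT^*$ be the space consisting of $0$ and the initial forms of degree $s$ of the sections of $\mathcal O_A(n\Theta)$. By Riemann--Roch and Theorem~\ref{22},
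\begin{equation}\label{eq:22}
 n^g=\sum_{s\le ng}\dim R_{n,s}.
\end{equation}
Choose a smooth point $y$ of $Y$. Choose linear coordinates such that $y=[1:0:\cdots:0]$ and the tangent space to $Y$ at $y$ is $x_{\rho+1}=\cdots=x_g=0$. Setting $x_1=1$, regard $R_{n,s}$ as a space of polynomials of degree at most $s$ in $x_2,\dots,x_g$. Put $\nu:=\max(0,\lceil s-nt_1\rceil)$. By our assumption, and since $Y$ is smooth at $y$, these polynomials lie in the $\nu$-th power of the ideal of $Y$ in the local ring at $y$. So their homogeneous parts of lowest degree lie in $(x_{\rho+1},\dots,x_g)^\nu$. These parts span a space of the same dimension as $R_{n,s}$. Hence
\[ \dim R_{n,s}\le\#\{\alpha\in\Z_{\ge0}^g\mid |\alpha|=s,\ \alpha_1+\dots+\alpha_\rho\le nt_1\}. \]
Insert this in (\ref{eq:22}), divide by $n^g$ and let $n\to\infty$. We get
\[ 1\le\frac{t_1^{\,\rho}}{\rho!}\cdot\frac{g^{\,g-\rho}}{(g-\rho)!}\le\Bigl(\frac{e\,t_1}{\rho}\Bigr)^{\rho}e^g. \]
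But $\rho\ge g/7$ and $et_1/\rho\le e/3000<e^{-7}$, so the right side is less than $1$. This proves the claim.

Take $\xi$ as in (\ref{eq:21}) and put $\mu:=\mult_Y\xi_s$. Some Hasse derivative $G$ of order $\mu$ of the polynomial $\xi_s$ is not identically zero on $Y$. It is a form of degree $s-\mu>nt_1$. A Hasse derivative of order $\mu$ lowers multiplicities by at most $\mu$. So Lemma~\ref{23} gives, for $z\in Z(A,\lambda)$,
\[ \mult_zG\ge s-nt-\mu\ge(1-t/t_1)\deg G=0.979\,\deg G.\qedhere \]
\end{proof}

We shall use the following inequality twice. If $Y\subset \PP(T)$ is a subvariety of positive dimension and $G$ is a form not identically zero on $Y$, then
\begin{equation}\label{eq:23}
 \mult_z(Y\cdot\operatorname{div}G)\ge\mult_zY\cdot\mult_zG
\end{equation}
at every point $z$; see \cite[Corollary 12.4]{fulton}.

\begin{prop}\label{25}
There is an effective $\Q$-cycle $\Gamma$ on $\PP(T)$ such that
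\begin{equation}\label{eq:24}
 \dim\Gamma\le g/7,\qquad \deg\Gamma\le0.979^{-g},\qquad \mult_z\Gamma\ge1\ \text{ for all } z\in Z(A,\lambda).
\end{equation}
\end{prop}

\begin{proof}
Start with the cycle $[\PP(T)]$. As long as the dimension is at least $g/7$, replace each component $Y$ by
\[ (0.979\,\deg G)^{-1}\;Y\cdot\operatorname{div}G, \]
where $G$ is given by Lemma~\ref{24} for $Y$. This lowers the dimension by one and divides the degree by $0.979$. By (\ref{eq:23}) it does not lower the multiplicity at any point of $Z(A,\lambda)$. The process stops after fewer than $g$ steps.
\end{proof}

\section{Random isotropic subspaces}\label{sec:3}

Let $(H,h)$ be a non-degenerate Hermitian space over $\F_q$, with $h$ linear in the first variable. We extend $h$ by linearity to a map $H_k\times H\to k$, where $H_k:=H\otimes_{\F_q}k$.

\begin{lemma}\label{31}
Suppose that $n:=\dim H\ge10$, and let $0\ne y\in H_k$. Then $h(y,w)=0$ holds for at most one third of the non-zero isotropic vectors $w\in H$, and for at most one third of the non-isotropic ones.
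\end{lemma}

\begin{proof}
Expanding $y$ in a basis of $k$ over $\F_q$, we see that the solutions $w$ lie in a hyperplane of $H$. The number of non-zero isotropic vectors in $H$ is
\[ I_n=\bigl(p^n-(-1)^n\bigr)\bigl(p^{n-1}+(-1)^n\bigr). \]
A hyperplane contains $I_{n-1}$ of them if it is non-degenerate, and $qI_{n-2}+q-1$ otherwise. For $n\ge10$, these last two numbers are within one percent of $p^{2n-3}$, and $I_n$ is within one percent of $p^{2n-1}$. So the two proportions are at most
\[ \frac{1.01}{0.99\,p^2}\qquad\text{and}\qquad\frac{p^{2n-2}(1-0.99/p)}{p^{2n}(1-1.01/p)-1}. \]
Both are less than $1/3$.
\end{proof}

\begin{prop}\label{32}
Suppose that $\dim H=g$. Let $Z\subset\PP(H_k)$ be a subset for which there is an effective $\Q$-cycle $\Gamma$ with the three properties in \eqref{eq:24}. Let $S\subset H$ be a totally isotropic subspace of dimension $j$, chosen uniformly at random. Then $\PP(S^\perp_k)$ meets $Z$ with probability at most
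\[ \delta:=4e^{-0.0117\,g}. \]
\end{prop}

\begin{proof}
We choose $w_1,\dots,w_j\in H$ one after another. Put $H_0:=H$ and $H_i:=\{w_1,\dots,w_i\}^\perp$, and let $R_i$ be the radical of $H_i$. We consider two rules.
\begin{itemize}
\item[(a)] $w_i$ is uniform among the non-isotropic vectors of $H_{i-1}$. Then $R_i=0$.
\item[(b)] $w_i$ is uniform among the isotropic vectors of $H_{i-1}\smallsetminus R_{i-1}$. Then $R_i$ is the span of $w_1,\dots,w_i$.
\end{itemize}
We claim that under either rule
\begin{equation}\label{eq:31}
 \Pr\bigl[\,Z\cap\PP(H_{j,k})\not\subset\PP(R_{j,k})\,\bigr]\le\delta/2 .
\end{equation}

Define cycles $\Gamma_i$ on $\PP(H_{i,k})$, starting from $\Gamma_0:=\Gamma$. To obtain $\Gamma_i$, treat each component $Y$ of $\Gamma_{i-1}$ as follows, keeping its coefficient. If $Y\subset\PP(R_{i-1,k})$, discard it. Otherwise keep $Y$ if it lies in $\PP(H_{i,k})$, and if it does not, replace it by its intersection cycle with the hyperplane $h(\,\cdot\,,w_i)=0$. This intersection is zero when $Y$ is a point.

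For a cycle $\sum a_YY$ put
\[ \Bigl\|\sum a_YY\Bigr\|:=\sum a_Y\,4^{\dim Y}\deg Y. \]
Fix $w_1,\dots,w_{i-1}$, and let $Y$ be a component that is not discarded. It has a point outside $\PP(R_{i-1,k})$. Apply Lemma~\ref{31} to the image of this point and to the space $H_{i-1}/R_{i-1}$, which is non-degenerate of dimension at least $g-2j\ge10$. We find that $Y$ is kept with probability at most $1/3$. If it is not kept, its contribution is divided by at least $4$. Since $\frac13+\frac23\cdot\frac14=\frac12$, the expected value of $\|\Gamma_j\|$ is at most
\[ 2^{-j}\|\Gamma\|\le2\bigl(2^{-1/3}\cdot4^{1/7}\cdot 0.979^{-1}\bigr)^g\le 2e^{-0.0117\,g}. \]

Now let $z\in Z$ lie in $\PP(H_{j,k})$ but not in $\PP(R_{j,k})$. As the radicals increase, $z$ lies on no discarded component. It lies on all the hyperplanes, so (\ref{eq:23}) gives $\mult_z\Gamma_j\ge\mult_z\Gamma\ge1$. The multiplicity of a projective variety at a point is at most its degree, and hence $\|\Gamma_j\|\ge1$. Markov's inequality now proves (\ref{eq:31}).

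By Witt's theorem, the uniform distribution is the only distribution on totally isotropic subspaces of dimension $j$ that is invariant under the unitary group. Under rule (b) we may therefore take $S=R_j$ and $S^\perp=H_j$. So $Z$ meets $\PP(S_k^\perp)\smallsetminus\PP(S_k)$ with probability at most $\delta/2$. Under rule (a) the space $H_j$ is non-degenerate of dimension $g-j\ge2j$, so it contains totally isotropic subspaces of dimension $j$. We may take for $S$ one of these, chosen uniformly. So $Z$ meets $\PP(S_k)$ with probability at most $\delta/2$. Adding the two bounds proves the proposition.
\end{proof}

\section{Neighbours of a superspecial point}\label{sec:4}

Let $(A,\lambda)\in\Lambda_g$, and let $M$ be its Dieudonn\'e module. It carries a perfect alternating pairing with $\langle Fx,y\rangle=\langle x,Vy\rangle^\sigma$, and $T=\Lie A=M/VM$. By \cite[Proposition 6.1]{li-oort}, in the form given in \cite[Theorem 5.1]{yu}, the module $M$ has a symplectic basis $X_1,Y_1,\dots,X_g,Y_g$ with
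\begin{equation}\label{eq:41}
 FX_i=-Y_i,\qquad FY_i=pX_i .
\end{equation}
In particular $FM=VM$, and the isomorphism class of $(M,\langle\,,\rangle)$ does not depend on $(A,\lambda)$.

\subsection{}\label{sec:41}
The operator $\tau:=-V^{-1}F$ is a $\sigma^2$-linear bijection of $M$ that fixes the basis (\ref{eq:41}). Its fixed points in $T$ form an $\F_q$-space $H$ with $H_k=T$. The formula $h(x,y):=\langle x,Vy\rangle \bmod p$ defines a Hermitian form on $H$, and the images of the $X_i$ are an orthonormal basis.

A \emph{splitting} of $M$ is a decomposition $M=M^+\oplus M^0\oplus M^-$ into Dieudonn\'e submodules such that $M^+$ and $M^-$ are isotropic of rank $2j$, and $M^0$ is orthogonal to both. On each summand $F$ and $V$ have the same image, so each summand is stable under $\tau$. We call
\begin{equation}\label{eq:42}
 M':=V^{-1}M^+\oplus M^0\oplus VM^-\subset M[1/p]
\end{equation}
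a \emph{neighbour} of $M$. The subspace $(VM'+VM)/VM$ of $T$ is the image of $M^+$. It is therefore of the form $S_k$ for a totally isotropic subspace $S=S(M')\subset H$ of dimension $j$. The image of $M^+\oplus M^0$ in $T$ is orthogonal to $S$ and has dimension $g-j$, so it equals $S^\perp_k$.

\begin{lemma}\label{41}
{\rm (1)} A neighbour $M'$ is a self-dual Dieudonn\'e lattice with $FM'=VM'$, and $M$ is a neighbour of $M'$.

{\rm (2)} The set of neighbours of $M$ is finite and non-empty.

{\rm (3)} Every totally isotropic subspace of $H$ of dimension $j$ equals $S(M')$ for the same number of neighbours $M'$.
\end{lemma}

\begin{proof}
(1) For $x\in M^+$ and $y\in M^-$ one has $\langle V^{-1}x,Vy\rangle^\sigma=-\langle\tau x,y\rangle$. So $V^{-1}M^+$ and $VM^-$ are in perfect duality, and $M'$ is self-dual. Each summand in (\ref{eq:42}) is stable under $F$ and $V$, which have the same image on it. The splitting $(VM^-,M^0,V^{-1}M^+)$ of $M'$ gives the neighbour $M$.

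(2) A neighbour is determined by a $\tau$-stable subspace of the $k$-space $V^{-1}M/VM$, and there are finitely many of these. For existence, choose $a_+,a_-\in\Z_q$ of norm $-1$ that are distinct modulo $p$. Let $M^\pm$ be spanned by the vectors $X_{2i-1}+a_\pm X_{2i}$ for $i\le j$ and their images under $V$. Let $M^0$ be spanned by the $X_i$ and $Y_i$ with $i>2j$. This is a splitting.

(3) The lattice $L:=\bigoplus_i\Z_qX_i$ is unimodular for the Hermitian form $\langle x,Vy\rangle$. Any $\gamma\in U(L)$ extends to an automorphism of $(M,\langle\,,\rangle)$ by the rule $\gamma(Vx)=V\gamma(x)$. As $\Z_q/\Z_p$ is unramified, the unitary group scheme of $L$ is smooth, so $U(L)\to U(H)$ is surjective. The map $M'\mapsto S(M')$ is $U(L)$-equivariant, and the assertion follows from Witt's theorem.
\end{proof}

\subsection{}\label{sec:42}
Let $M'$ be a neighbour of $M$. The lattices $M\cap M'$ and $M'$ define abelian varieties $B$ and $A'$, with purely inseparable isogenies
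\[ A\xleftarrow{\ \varphi\ }B\xrightarrow{\ \psi\ }A'. \]
Since $M'$ is self-dual, $A'$ has a principal polarization $\lambda'$ with $\psi^*\lambda'=\varphi^*\lambda$. Since $FM'=VM'$, the variety $A'$ has $a$-number $g$, and so it is superspecial \cite{oort}.

\begin{prop}\label{42}
Put $S=S(M')$. If $\PP(S_k^\perp)$ does not meet $Z(A,\lambda)$, then
\[ \eps(A',\lambda')\ge\min\bigl(p\,\eps(A,\lambda),\ t/p\bigr). \]
\end{prop}

\begin{proof}
We have $M\cap M'=M^+\oplus M^0\oplus VM^-$. So the splitting decomposes the formal groups of $A$, $B$ and $A'$ into three factors, compatibly with $\varphi$ and $\psi$. The inclusions $VM^-\subset M^-$ and $M^+\subset V^{-1}M^+$ correspond to isogenies of degree $p^j$ between formal groups of dimension $j$, and these isogenies vanish on tangent spaces. Up to isomorphism they are the relative Frobenius maps. Thus in suitable formal coordinates $(x^+,x^0,x^-)$ on $B$, and on $A$ and $A'$,
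\[ \varphi(x^+,x^0,x^-)=\bigl(x^+,x^0,(x^-)^p\bigr),\qquad
   \psi(x^+,x^0,x^-)=\bigl((x^+)^p,x^0,x^-\bigr). \]

Every integral curve in $A'$ through $0$ is the image of $\psi f$ for some curve $f$ in $B$, and $d(\psi f)=d(\varphi f)$. The maps $f$, $\varphi f$ and $\psi f$ take the value $0$ at the same points. Let $P$ be such a point, and let $a,b,c\le\infty$ be the orders at $P$ of the three components of $f$. Then
\begin{equation}\label{eq:43}
 m_P(\varphi f)=\min(a,b,pc),\qquad m_P(\psi f)=\min(pa,b,c).
\end{equation}

Suppose first that $d(\varphi f)\ge t\,m(\varphi f)$. By (\ref{eq:43}) we have $m(\psi f)\le p\,m(\varphi f)$. Hence $d(\psi f)/m(\psi f)\ge t/p$.

Suppose next that $d(\varphi f)<t\,m(\varphi f)$. Then all tangents of $\varphi f$ belong to $Z(A,\lambda)$. So none of them lies in $S_k^\perp$, which is the tangent space of the first two factors. This means that $pc\le\min(a,b)$ at every $P$. By (\ref{eq:43}) we get $m(\psi f)=m(\varphi f)/p$. Hence $d(\psi f)/m(\psi f)\ge p\,\eps(A,\lambda)$.
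\end{proof}

Combining Propositions~\ref{25}, \ref{32} and \ref{42} with Lemma~\ref{41}(3), we obtain

\begin{thm}\label{43}
For every $(A,\lambda)\in\Lambda_g$, the inequality
\begin{equation}\label{eq:44}
 \eps(A',\lambda')\ge\min\bigl(p\,\eps(A,\lambda),\ t/p\bigr)
\end{equation}
fails for at most a proportion $\delta$ of the neighbours $M'$ of $M$.
\end{thm}

\section{Comparison of masses}\label{sec:5}

Fix an integer $N\ge3$ prime to $p$ and a primitive $N$-th root of unity in $k$. Let $\Sigma$ be the finite set of isomorphism classes of superspecial principally polarized abelian varieties of dimension $g$ with a symplectic level-$N$ structure. These objects have no non-trivial automorphisms. So the fibre of $\Sigma\to\Lambda_g$ over $(A,\lambda)$ has $|\Sp_{2g}(\Z/N\Z)|/|\Aut(A,\lambda)|$ elements. For $\Lambda\subset\Lambda_g$, the quotient $\Mass(\Lambda)/\Mass(\Lambda_g)$ is thus the proportion of the points of $\Sigma$ that lie over $\Lambda$.

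\begin{proof}[Proof of Theorem~\ref{12}]
By Lemma~\ref{21} we may assume $g>10^6$. Let $\mathcal E$ be the set of pairs $(x,M')$, where $x\in\Sigma$ and $M'$ is a neighbour of the Dieudonn\'e module $M_x$ of $x$. The quasi-isogeny $\psi\varphi^{-1}$ of Subsection~\ref{sec:42} preserves the polarizations and induces an isomorphism on $N$-torsion. It therefore carries $x$ to a point $x'\in\Sigma$ with Dieudonn\'e module $M'$. By Lemma~\ref{41}(1), the map $(x,M')\mapsto(x',M_x)$ is an involution of $\mathcal E$.

All the modules $M_x$ are isomorphic, so they have the same number of neighbours. Hence, if $(x,M')$ is uniformly distributed in $\mathcal E$, then $x$ is uniformly distributed in $\Sigma$. Because of the involution, so is $x'$.

For $i\ge0$ let $b_i$ be the proportion of the points of $\Sigma$ whose Seshadri constant is less than $\min(p^i,t/p)$. By Lemma~\ref{21} we have $b_0=0$. If $x$ has Seshadri constant at least $\min(p^i,t/p)$ and (\ref{eq:44}) holds for $(x,M')$, then $x'$ has Seshadri constant at least $\min(p^{i+1},t/p)$. So Theorem~\ref{43} gives
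\[ b_{i+1}\le b_i+\delta . \]
Since $p^g\ge t/p$, the proportion of points with Seshadri constant less than $t/p$ is
\[ b_g\le g\delta=4g\,e^{-0.0117\,g}\le e^{-g/100}. \]
This is (\ref{eq:12}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{13}]
The upper bound is the general inequality $\eps^g\le\Theta^g=g!$. Let $\mathcal A$ be the moduli scheme over $\Z[\zeta_N,1/N]$ of principally polarized abelian schemes of dimension $g$ with symplectic level-$N$ structure. It is smooth, with geometrically irreducible fibres \cite[Chapter IV]{faltings-chai}. Let $\pi$ be the blow-up of the universal abelian scheme along its zero section, and let $D$ be the exceptional divisor. Let $\theta$ be a $\Q$-line bundle that induces the polarization.

On a geometric fibre, and for rational $s>0$, the class $\pi^*\theta-sD$ is nef exactly when $s\le\eps$. It is ample for small $s$, and hence for all $s<\eps$. By Theorem~\ref{12} there is a superspecial point with $\eps\ge10^{-6}g/p$. Ampleness is an open condition on the base. So for each rational $s$ with $0<s<10^{-6}g/p$ we have $\eps\ge s$ on an open neighbourhood of this point in $\mathcal A$. This neighbourhood meets the fibre over $k$ in a dense open subset, and both assertions follow.
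\end{proof}

The neighbourhood in the last proof also contains the generic point of $\mathcal A$. Taking $p=2$ gives the statement on characteristic zero made in the introduction.

\begin{thebibliography}{99}

\bibitem{ambro-ito} F. Ambro and A. Ito, Successive minima of line bundles. {\it Adv. Math.} {\bf 365} (2020), 107045.

\bibitem{bauer} Th. Bauer, Seshadri constants and periods of polarized abelian varieties. {\it Math. Ann.} {\bf 312} (1998), 607--623.

\bibitem{buser-sarnak} P. Buser and P. Sarnak, On the period matrix of a Riemann surface of large genus. {\it Invent. Math.} {\bf 117} (1994), 27--56.

\bibitem{ekl} L. Ein, O. K\"uchle and R. Lazarsfeld, Local positivity of ample line bundles. {\it J. Differential Geom.} {\bf 42} (1995), 193--219.

\bibitem{ekedahl} T. Ekedahl, On supersingular curves and abelian varieties. {\it Math. Scand.} {\bf 60} (1987), 151--178.

\bibitem{faltings-chai} G. Faltings and C.-L. Chai, {\it Degeneration of abelian varieties}. Springer, 1990.

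\bibitem{fulton} W. Fulton, {\it Intersection theory}. Second edition, Springer, 1998.

\bibitem{hacon} C. D. Hacon, Singularities of pluri-theta divisors in char $p>0$. In {\it Algebraic geometry in East Asia -- Taipei 2011}, Adv. Stud. Pure Math. {\bf 65} (2015), 117--122.

\bibitem{hashimoto-ibukiyama} K. Hashimoto and T. Ibukiyama, On class numbers of positive definite binary quaternion hermitian forms. {\it J. Fac. Sci. Univ. Tokyo Sect. IA Math.} {\bf 27} (1980), 549--601.

\bibitem{kneser} M. Kneser, Klassenzahlen definiter quadratischer Formen. {\it Arch. Math.} {\bf 8} (1957), 241--250.

\bibitem{lazarsfeld} R. Lazarsfeld, Lengths of periods and Seshadri constants of abelian varieties. {\it Math. Res. Lett.} {\bf 3} (1996), 439--447.

\bibitem{lazarsfeld-mustata} R. Lazarsfeld and M. Musta\c{t}\u{a}, Convex bodies associated to linear series. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 42} (2009), 783--835.

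\bibitem{li-oort} K.-Z. Li and F. Oort, {\it Moduli of supersingular abelian varieties}. Lecture Notes in Math. {\bf 1680}, Springer, 1998.

\bibitem{lozovanu} V. Lozovanu, Singular divisors and syzygies of polarized abelian threefolds. arXiv:1803.08780.

\bibitem{murayama} T. Murayama, Frobenius--Seshadri constants and characterizations of projective space. {\it Math. Res. Lett.} {\bf 25} (2018), 905--936.

\bibitem{mustata-schwede} M. Musta\c{t}\u{a} and K. Schwede, A Frobenius variant of Seshadri constants. {\it Math. Ann.} {\bf 358} (2014), 861--878.

\bibitem{oort} F. Oort, Which abelian surfaces are products of elliptic curves? {\it Math. Ann.} {\bf 214} (1975), 35--47.

\bibitem{yu} C.-F. Yu, An exact geometric mass formula. {\it Int. Math. Res. Not.} (2008). Numbering as in the arXiv version of June 2007.

\bibitem{nakamaye} M. Nakamaye, Seshadri constants on abelian varieties. {\it Amer. J. Math.} {\bf 118} (1996), 621--635.

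\end{thebibliography}

\end{document}
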